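\documentclass[11pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pn}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title{Optimal Lebesgue constants of orthogonal projections on arbitrary compact sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare orthogonal projections with best approximations in the maximum norm without any regularity assumption on the measure or on the underlying set. For every probability measure in the complex plane, the Lebesgue function of the projection of degree $n$ has $L^2$ norm at most $1+\frac75\log(n+1)$. We deduce that every compact set in the plane with more than $n$ points carries a finitely supported measure whose projection has Lebesgue constant at most $1+\frac75\log(n+1)$. Thus weighted least squares, with weights that do not depend on the function, comes within a logarithmic factor of best approximation on any such set. In $d\geq2$ real or complex variables the corresponding bound is $9(2n+1)^{(d-1)/2}$. Both orders are optimal, and they replace the order $n^{d/2}$ given by the Kadec--Snobar theorem. The bounds hold in every weighted maximum norm. This gives near-best projections onto rational functions with prescribed poles, and polynomial projections with strongly localized errors.
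\end{abstract}

\section{Introduction}\label{sec:intro}
Projection onto polynomials in the least-squares sense is a basic tool of spectral methods and of data fitting. It is linear and easy to compute, whereas the best approximation in the maximum norm has to be found by a separate iteration for each function. One therefore wants to know how much accuracy is lost by using the former in place of the latter. For Gegenbauer weights, Wang (2020) determined this loss for analytic and piecewise smooth functions, and showed that for algebraic singularities the large errors are confined to neighborhoods of a few points. Finer pointwise results were obtained by Wang (2023) and Xiang \emph{et al.} (2023). All of these rely on explicit knowledge of the orthogonal polynomials.

Let $\Pn_n$ be the space of polynomials of total degree at most $n$ in $d$ complex variables, and let $N_n=\binom{n+d}{d}$ be its dimension. Let $\mu$ be a positive measure on a compact set $\Omega\subset\C^d$, and let $p_1,\ldots,p_{N_n}$ be an orthonormal basis of $\Pn_n$ in $L^2(\mu)$. The orthogonal projection onto $\Pn_n$ is
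\begin{equation}\label{eq:S}
S_n^{\mu}(f,z)=\int K_n^{\mu}(z,\zeta)f(\zeta)\dd\mu(\zeta),\qquad
K_n^{\mu}(z,\zeta)=\sum_{a=1}^{N_n}p_a(z)\overline{p_a(\zeta)}.
\end{equation}
Its Lebesgue function and Lebesgue constant are
\[
L_n^{\mu}(z)=\int|K_n^{\mu}(z,\zeta)|\dd\mu(\zeta),\qquad \Lambda_n(\mu)=\max_{z\in\Omega}L_n^{\mu}(z).
\]
Write $\|\cdot\|_\Omega$ for the maximum norm on $\Omega$ and $\mathcal B_n(f)$ for a best approximation to $f\in C(\Omega)$ from $\Pn_n$. Lebesgue's lemma states that
\begin{equation}\label{eq:Leb}
|f(z)-S_n^{\mu}(f,z)|\leq\big(1+L_n^{\mu}(z)\big)\,\|f-\mathcal B_n(f)\|_\Omega,\qquad z\in\Omega.
\end{equation}

The known estimates for norms of polynomial projections are of two kinds. Those of the first kind use special structure. On an interval, the Christoffel--Darboux formula gives $L_n^\mu=O(\log n)$ when the weight and the orthonormal polynomials are bounded (Freud, 1971). However, orthonormal polynomials can be of size $\sqrt n$ even for weights that are bounded below (Aptekarev \emph{et al.}, 2016); see Bessonov \& Nicolau (2026) for a recent account of their pointwise behavior. In the plane, K\"ovari \& Pommerenke (1967) proved that Faber projections have norm $O(\log n)$ on domains of bounded rotation. For an arbitrary continuum they obtained $O(n^{\alpha})$ with some $\alpha<1/2$.

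Estimates of the second kind hold on every set but use only the dimension of $\Pn_n$. Interpolation in Fekete points has norm at most $N_n$. By the theorem of Kadec \& Snobar (1971) there is a projection of norm at most $\sqrt{N_n}$, and least squares with respect to an optimal design in the sense of Kiefer \& Wolfowitz (1960) achieves this bound. To our knowledge, no bound of smaller order than $n^{d/2}$ has been available for arbitrary compact sets, even on the real line.

In this paper we find the correct order. For $n\geq1$ put
\begin{equation}\label{eq:Gamma}
\Gamma_n=\begin{cases}1+\frac75\log(n+1), & d=1,\\[4pt] 9\,(2n+1)^{(d-1)/2}, & d\geq2.\end{cases}
\end{equation}
Our results are the following.
\begin{itemize}
\item[(i)] For every measure $\mu$ for which \eqref{eq:S} is defined, the integral operator with kernel $|K_n^\mu|$ has norm at most $\Gamma_n$ on $L^2(\mu)$ (Theorem \ref{thm:mean}). Hence a loss much larger than $\Gamma_n$ in \eqref{eq:Leb} can occur only on a set of small measure, and this set does not depend on $f$.
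\item[(ii)] Every compact set $\Omega\subset\C^d$ on which no nonzero element of $\Pn_n$ vanishes carries a finitely supported measure with $\Lambda_n(\mu)\leq\Gamma_n$ (Theorem \ref{thm:main}). No projection has a norm of smaller order when $\Omega$ is an interval or a real ball.
\item[(iii)] In the plane, $O(n\log n)$ sample points suffice. On a finite set, a projection of norm at most $4\Gamma_n$ is produced by an explicit reweighting iteration (Section \ref{sec:compute}).
\item[(iv)] Statement (ii) holds with the same constant in every weighted maximum norm. We apply this to rational functions with prescribed poles and to error localization for piecewise analytic functions (Section \ref{sec:local}).
\end{itemize}

The proof of (i) follows Bernstein's dyadic Cauchy--Schwarz argument, which Yudin (1975) applied to Lebesgue constants on the torus. The new step is to replace the Euclidean distance, which is not adapted to a general measure, by a sequence of normalized polynomial kernels. A dimension count shows that $K_n^\mu$ is concentrated with respect to each such kernel. The kernels are then chosen by a balancing lemma of the type used by Tyler (1987), Bourguignon \emph{et al.} (1994) and Forster (2002). The overall plan is to bound the modulus of a projection kernel for all weights and then to optimize the weights. It was suggested by the work of Schild \emph{et al.} (2018) and Goranci \emph{et al.} (2024) on electrical flows in graphs.

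Section \ref{sec:prelim} collects notation and the results that we quote, and Section \ref{sec:obs} gives two examples that show what can be expected. Arbitrary measures are treated in Section \ref{sec:mean} and arbitrary compact sets in Section \ref{sec:sets}. Section \ref{sec:local} contains the applications, and Section \ref{sec:conclusion} lists the questions that remain.

\section{Preliminaries}\label{sec:prelim}
Throughout, $n\geq1$ and $\log$ is the natural logarithm. We regard $\R^d$ as a subset of $\C^d$. For measures on $\R^d$ the kernel $K_n^\mu$ is real on $\R^d\times\R^d$, so real functions are mapped to real polynomials.

\subsection{Reproducing kernels}
A positive Borel measure $\mu$ on $\C^d$ is \emph{$n$-admissible} if all polynomials belong to $L^2(\mu)$ and no nonzero element of $\Pn_n$ vanishes $\mu$-almost everywhere. A compact set $\Omega$ is \emph{$n$-determining} if no nonzero element of $\Pn_n$ vanishes on it. For $d=1$ this means that $\Omega$ has more than $n$ points. Every $n$-determining set carries an $n$-admissible probability measure, for instance one supported on $N_n$ suitable points.

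Let $e_n(z)$ be the column vector of all monomials of degree at most $n$. The measure $\mu$ is $n$-admissible exactly when its moments are finite and the Gram matrix $M=\int e_ne_n^*\dd\mu$ is invertible. In that case
\begin{equation}\label{eq:Gram}
K_n^\mu(z,\zeta)=e_n(\zeta)^*M^{-1}e_n(z),
\end{equation}
and orthonormality gives
\begin{equation}\label{eq:trace}
\int K_n^\mu(z,z)\dd\mu(z)=\iint|K_n^\mu(z,\zeta)|^2\dd\mu(z)\dd\mu(\zeta)=N_n.
\end{equation}

If $\mu$ is supported in $\Omega$ and $w$ is a positive continuous function on $\Omega$, we define
\begin{equation}\label{eq:Lw}
L_n^{\mu,w}(z)=w(z)\int\frac{|K_n^\mu(z,\zeta)|}{w(\zeta)}\dd\mu(\zeta),\qquad
\Lambda_n(\mu,w)=\max_{z\in\Omega}L_n^{\mu,w}(z).
\end{equation}
Then $\|wS_n^\mu(f)\|_\Omega\leq\Lambda_n(\mu,w)\|wf\|_\Omega$. Applying this to $f-p$ with $p\in\Pn_n$, we obtain
\begin{equation}\label{eq:Lebw}
\|w(f-S_n^\mu(f))\|_\Omega\leq\big(1+\Lambda_n(\mu,w)\big)\min_{p\in\Pn_n}\|w(f-p)\|_\Omega.
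\end{equation}

\begin{lemma}\label{lem:cont}
Let $\mu_j\to\mu$ weakly, where all the measures are supported in a compact set $\Omega$ and $\mu$ is $n$-admissible. Then $\mu_j$ is $n$-admissible for large $j$, and $K_n^{\mu_j}\to K_n^\mu$ uniformly on $\Omega\times\Omega$. Moreover, $L_n^{\mu_j,w}\to L_n^{\mu,w}$ uniformly on $\Omega$.
\end{lemma}
\begin{proof}
The Gram matrices converge, so the first two claims follow from \eqref{eq:Gram}. The functions $|K_n^\mu(z,\cdot)|/w$ with $z\in\Omega$ form a compact subset of $C(\Omega)$, and weak convergence is uniform on such a subset. This gives the last claim.
\end{proof}

\subsection{A minimax inequality and two lower bounds}
The only result from the literature on which our upper bounds depend is the following inequality of Fan (1972).

\begin{lemma}\label{lem:Fan}
Let $X$ be a nonempty compact convex subset of a Hausdorff topological vector space. Suppose that $\varphi:X\times X\to\R$ is continuous in its first variable and affine in its second, and that $\varphi(\rho,\rho)\leq0$ for all $\rho\in X$. Then there is $\rho\in X$ such that $\varphi(\rho,\sigma)\leq0$ for all $\sigma\in X$.
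\end{lemma}

For optimality we refer to Petras (1990) in one variable and to S\"undermann (1984) in several variables.

\begin{lemma}\label{lem:lower}
Every linear projection of $C[-1,1]$ onto $\Pn_n$ has norm at least $(4/\pi^2-o(1))\log n$. If $d\geq2$ and $B$ is the unit ball of $\R^d$, every linear projection of $C(B)$ onto $\Pn_n$ has norm at least $c_d\,n^{(d-1)/2}$, where $c_d>0$ depends only on $d$.
\end{lemma}

\section{Two observations}\label{sec:obs}
\subsection{Gegenbauer projections}\label{sec:Geg}
Let $\mu$ be the probability measure proportional to $(1-x^2)^{\lambda-1/2}\dd x$ on $[-1,1]$, with $\lambda>0$. Both $L_n^\mu(1)$ and $\Lambda_n(\mu)$ have exact order $n^\lambda$ (Lorch, 1959; see also Wang, 2020). Choose $f$ with $|f|\leq1$ and $S_n^\mu(f,1)=L_n^\mu(1)$. Markov's inequality, applied to $S_n^\mu(f)$, shows that $L_n^\mu(x)\geq cn^\lambda$ on $[1-cn^{-2},1]$ for some $c>0$. This interval has measure of order $n^{-2\lambda-1}$, so
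\[
\int(L_n^\mu)^r\dd\mu\geq c'\,n^{(r-2)\lambda-1}.
\]
For each $r>2$ the right-hand side grows like a power of $n$ once $\lambda$ is large enough.

\subsection{Interpolation}
Let $\Omega$ be the set of roots of unity of order $n+2$. Every $p\in\Pn_n$ satisfies $\sum_{\omega\in\Omega}\omega\,p(\omega)=0$. If we interpolate $f$ at all points of $\Omega$ except $\omega_0$, the interpolant therefore takes the value $-\omega_0^{-1}\sum_{\omega\neq\omega_0}\omega f(\omega)$ at $\omega_0$. Hence every interpolation projection on $\Omega$ has norm $n+1$.

These examples restrict the form of a general theorem in two ways.
\begin{itemize}
\item For an arbitrary measure, a logarithmic bound for the Lebesgue function can hold in $L^2(\mu)$ at best.
\item On an arbitrary set, a logarithmic bound in the maximum norm requires a suitable choice of the measure, and in general more nodes than unknowns.
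\end{itemize}
The next two sections show that both bounds are true.

\section{Optimal bounds for Lebesgue functions of arbitrary measures}\label{sec:mean}
We begin with the kernels that take the place of a distance.

\begin{definition}
Let $q=(q_1,\ldots,q_m)^T$ be a vector of polynomials in $\Pn_k$ without a common zero, and let $|q|$ be its Euclidean norm. The function
\[
G(z,\zeta)=\frac{q(\zeta)^*q(z)}{|q(z)|\,|q(\zeta)|}
\]
is called a \emph{normalized kernel of degree $k$}. It satisfies $|G|\leq1$ and $G(z,z)=1$.
\end{definition}

We think of $z$ and $\zeta$ as close when $|G(z,\zeta)|$ is close to $1$. The first lemma says that $K_n^\mu$ is concentrated on pairs that are close in this sense, whichever kernel $G$ is used.

\begin{lemma}\label{lem:trace}
If $\mu$ is $n$-admissible and $G$ is a normalized kernel of degree $k$, then
\begin{equation}\label{eq:conc}
\iint|K_n^\mu(z,\zeta)|^2\big(1-|G(z,\zeta)|^2\big)\dd\mu(z)\dd\mu(\zeta)\leq N_{n+k}-N_n.
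\end{equation}
\end{lemma}
\begin{proof}
Let $T$ be the integral operator on $L^2(\mu)$ with kernel
\[
K_n^\mu(z,\zeta)G(z,\zeta)=\sum_{a=1}^{N_n}\sum_{i=1}^{m}\phi_{ai}(z)\overline{\phi_{ai}(\zeta)},\qquad \phi_{ai}=\frac{p_aq_i}{|q|}.
\]
It is positive semidefinite. Every $\phi_{ai}$ lies in $|q|^{-1}\Pn_{n+k}$, so $T$ has at most $N_{n+k}$ nonzero eigenvalues. Since $G(z,z)=1$, their sum is $N_n$ by \eqref{eq:trace}. The sum of their squares is $\iint|K_n^\mu|^2|G|^2\dd\mu\dd\mu$, and by the Cauchy--Schwarz inequality it is at least $N_n^2/N_{n+k}$. Using \eqref{eq:trace} again, the left-hand side of \eqref{eq:conc} is at most
\[
N_n-\frac{N_n^2}{N_{n+k}}=\frac{N_n}{N_{n+k}}\,(N_{n+k}-N_n)\leq N_{n+k}-N_n.\qedhere
\]
\end{proof}

The second lemma provides a kernel for which few pairs are close. It is the balancing lemma mentioned in the introduction, and we include a proof.

\begin{lemma}\label{lem:balance}
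Let $\rho$ be a compactly supported probability measure that is absolutely continuous with respect to Lebesgue measure on $\C^d$. For every $k\geq0$ there is a normalized kernel $G$ of degree $k$ such that
\begin{equation}\label{eq:balance}
\iint|G(z,\zeta)|^2\dd\rho(z)\dd\rho(\zeta)=\frac1{N_k}.
\end{equation}
\end{lemma}
\begin{proof}
Write $m=N_k$ and $e=e_k$. One entry of $e$ is the constant $1$, so $|e|\geq1$ everywhere. We first claim that there is $\tau\in(0,1)$ such that
\begin{equation}\label{eq:small}
\rho\{z:|\xi^*e(z)|<\tau\}\leq\frac1{2m}\qquad\text{for all unit vectors }\xi\in\C^m.
\end{equation}
Otherwise there are unit vectors $\xi_j$ with $\rho\{|\xi_j^*e|<1/j\}>1/(2m)$, and we may assume that $\xi_j\to\xi$. The polynomials $\xi_j^*e$ converge uniformly on the support of $\rho$. Hence $\rho\{|\xi^*e|\leq t\}\geq1/(2m)$ for every $t>0$, and so also for $t=0$. This is impossible, because the zero set of a nonzero polynomial has Lebesgue measure zero.

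On the set of $m\times m$ matrices $A$ with $|\det A|=1$, consider the continuous function
\[
\Phi(A)=\int\log|Ae(z)|\dd\rho(z).
\]
Let $s\geq1$ be the largest singular value of $A$ and $\xi$ a corresponding unit right singular vector. Then $|Ae|\geq s|\xi^*e|$. The smallest singular value of $A$ is at least $s^{-(m-1)}$, so also $|Ae|\geq s^{-(m-1)}$. We use the second bound on the set in \eqref{eq:small}, whose measure we call $\beta$, and the first bound elsewhere. This gives
\[
\Phi(A)\geq(1-\beta)\log(s\tau)-\beta(m-1)\log s\geq\tfrac12\log s+\log\tau.
\]
Therefore $\Phi$ attains its minimum, say at $A$. Put $q=Ae$, which has no zero, and $u=q/|q|$.

If $H$ is Hermitian with trace zero, then $\det\exp(tH)=1$, and so
\[
0=\frac{\mathrm d}{\mathrm dt}\Phi\big(\exp(tH)A\big)\Big|_{t=0}=\int u^*Hu\dd\rho=\operatorname{tr}(HU),\qquad U=\int uu^*\dd\rho.
\]
Thus the Hermitian matrix $U$ is a multiple of the identity. Its trace is $1$, so $U=I/m$. For $G(z,\zeta)=u(\zeta)^*u(z)$, the left-hand side of \eqref{eq:balance} equals $\operatorname{tr}(U^2)=1/m$.
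\end{proof}

Let $A_n^\mu$ be the operator on $L^2(\mu)$ given by
\[
A_n^\mu g(z)=\int|K_n^\mu(z,\zeta)|\,g(\zeta)\dd\mu(\zeta),
\]
and let $\gamma_n$ be the supremum of $\|A_n^\mu\|$ over all $n$-admissible measures on $\C^d$.

\begin{theorem}\label{thm:mean}
For all $n\geq1$ and $d\geq1$ we have $\gamma_n<\Gamma_n$, where $\Gamma_n$ is defined by \eqref{eq:Gamma}.
\end{theorem}
\begin{proof}
Write $K=K_n^\mu$. The kernel $|K|$ is symmetric, nonnegative and square integrable. Hence $\|A_n^\mu\|$ is the supremum of
\[
Q_\mu(g)=\iint|K(z,\zeta)|\,g(z)g(\zeta)\dd\mu(z)\dd\mu(\zeta)
\]
over all $g\geq0$ with $\int g^2\dd\mu=1$.

\emph{Step 1: a multiscale bound.} Assume first that $\mu$ is compactly supported and absolutely continuous on $\C^d$. Fix such a $g$ and put $\mathrm d\rho=g^2\dd\mu$. Let $0=k_0<k_1<\cdots<k_J$ be integers. Lemma \ref{lem:balance} gives a normalized kernel $G_j$ of degree $k_j$ for the measure $\rho$. Put $b_j=|G_j|^2$. Then $0\leq b_j\leq1$, and $b_0=1$ because $G_0$ has degree zero. For all pairs $(z,\zeta)$,
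\[
1=\sum_{j=1}^{J}b_0\cdots b_{j-1}(1-b_j)+b_0\cdots b_J\leq\sum_{j=1}^{J}b_{j-1}(1-b_j)+b_J.
\]
We insert this into $Q_\mu(g)$ and apply the Cauchy--Schwarz inequality in $L^2(\mu\times\mu)$ to each term. Since $(1-b_j)^2\leq1-b_j$ and $b_{j-1}^2\leq b_{j-1}$, Lemma \ref{lem:trace} and \eqref{eq:balance} show that the $j$th term is at most
\[
\Big(\iint|K|^2(1-b_j)\dd\mu\dd\mu\Big)^{1/2}\Big(\iint b_{j-1}\dd\rho\dd\rho\Big)^{1/2}
\leq\Big(\frac{N_{n+k_j}-N_n}{N_{k_{j-1}}}\Big)^{1/2}.
\]
The last term is estimated in the same way, with \eqref{eq:trace} in place of Lemma \ref{lem:trace}. Therefore
\begin{equation}\label{eq:multi}
\|A_n^\mu\|\leq\sum_{j=1}^{J}\Big(\frac{N_{n+k_j}-N_n}{N_{k_{j-1}}}\Big)^{1/2}+\Big(\frac{N_n}{N_{k_J}}\Big)^{1/2}.
\end{equation}

\emph{Step 2: removal of the assumptions on $\mu$.} The right-hand side of \eqref{eq:multi} does not depend on $\mu$. If $\mu$ is $n$-admissible with compact support, let $\mu_t$ be its convolution with the uniform probability measure on the ball of radius $t$ in $\C^d$. For continuous $g\geq0$, Lemma \ref{lem:cont} gives $Q_{\mu_t}(g)\to Q_\mu(g)$ as $t\to0$, and also $\int g^2\dd\mu_t\to\int g^2\dd\mu$. Continuous functions are dense in $L^2(\mu)$, so \eqref{eq:multi} holds for $\mu$. If the support is unbounded, we restrict $\mu$ to the ball of radius $R$ and let $R\to\infty$. The kernels converge pointwise by \eqref{eq:Gram}, and \eqref{eq:multi} follows from Fatou's lemma. Thus the right-hand side of \eqref{eq:multi} is an upper bound for $\gamma_n$.

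\emph{Step 3: the case $d=1$.} Here $N_k=k+1$. Write $n+1=8^Js$ with $1\leq s<8$, and take $k_j=8^j-1$. Each term of the sum in \eqref{eq:multi} is at most $\sqrt8$, and the last term is $\sqrt s$. Put $\kappa=\sqrt8/\log8=1.360\ldots$. The function $\sqrt s-1-\kappa\log s$ is convex in $\log s$ and nonpositive at $s=1$ and $s=8$, so it is nonpositive in between. Hence
\[
\gamma_n\leq\sqrt8\,J+1+\kappa\log s=1+\kappa\log(n+1)<\Gamma_n.
\]

\emph{Step 4: the case $d\geq2$.} Take $k_j=2^j-1$, and let $J$ be the largest index with $k_J\leq n$. Put $D=(2n+1)^{d-1}$. For $i\leq2n$ there are at most $(i+1)^{d-1}\leq D$ monomials of degree exactly $i$. Hence $N_{n+k_j}-N_n\leq2^jD$. Moreover $N_k\geq(k+1)^2/2$, so $N_{k_{j-1}}\geq2^{2j-3}$. The sum in \eqref{eq:multi} is thus at most
\[
\sqrt D\,\sum_{j=1}^\infty2^{(3-j)/2}=(4+2\sqrt2)\sqrt D.
\]
Finally, $n+1<2(k_J+1)$, so that
\[
\frac{N_n}{N_{k_J}}=\prod_{i=1}^{d}\frac{n+i}{k_J+i}\leq2^d\leq2D.
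\]
We conclude that $\gamma_n\leq(4+3\sqrt2)\sqrt D<9\sqrt D=\Gamma_n$.
\end{proof}

Since $L_n^\mu=A_n^\mu1$, Chebyshev's inequality and \eqref{eq:Leb} give the following consequence.

\begin{corollary}\label{cor:mean}
Let $\mu$ be an $n$-admissible probability measure on a compact set $\Omega$. Then $\|L_n^\mu\|_{L^2(\mu)}\leq\Gamma_n$. For each $t\geq1$ there is a set $Z$ with $\mu(Z)\leq t^{-2}$ such that
\[
|f(z)-S_n^\mu(f,z)|\leq(1+t\,\Gamma_n)\,\|f-\mathcal B_n(f)\|_\Omega
\]
for all $z\in\Omega\setminus Z$ and all $f\in C(\Omega)$.
\end{corollary}

\begin{remark}
For Gegenbauer weights, the loss $n^\lambda$ in \eqref{eq:Leb} occurs near the endpoints, where the measure is small. Corollary \ref{cor:mean} shows that the confinement of large losses to a small set is a property of all measures, including singular, discrete and planar ones. By Section \ref{sec:Geg}, the exponent $2$ cannot be increased.
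\end{remark}

\section{Optimal Lebesgue constants on arbitrary compact sets}\label{sec:sets}
The Lebesgue function can be large only where the measure is small. This suggests adding mass wherever it is large. Doing so changes the Lebesgue function, but Theorem \ref{thm:mean} applies to the new measure as well, and Lemma \ref{lem:Fan} then provides an equilibrium.

\subsection{Existence of near-best orthogonal projections}
\begin{theorem}\label{thm:main}
Let $\Omega\subset\C^d$ be compact and $n$-determining, and let $w$ be a positive continuous function on $\Omega$.
\begin{itemize}
\item[\rm(i)] Let $\nu_0$ be an $n$-admissible probability measure on $\Omega$ and let $0<\varepsilon<1$. There is a probability measure $\rho$ on $\Omega$ such that $\mu=w^2\big((1-\varepsilon)\nu_0+\varepsilon\rho\big)$ satisfies $\Lambda_n(\mu,w)\leq\gamma_n/\sqrt\varepsilon$.
\item[\rm(ii)] There is a finitely supported $n$-admissible measure $\mu$ on $\Omega$ with $\Lambda_n(\mu,w)<\Gamma_n$. Consequently, for all $f\in C(\Omega)$,
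\begin{equation}\label{eq:main}
\|w(f-S_n^\mu(f))\|_\Omega\leq(1+\Gamma_n)\min_{p\in\Pn_n}\|w(f-p)\|_\Omega.
\end{equation}
\end{itemize}
For each $d$, the order of $\Gamma_n$ as $n\to\infty$ cannot be improved, here or in Theorem \ref{thm:mean}.
\end{theorem}
\begin{proof}
Let $X$ be the set of probability measures on $\Omega$. It is convex, and it is compact and metrizable in the weak topology. For $\rho\in X$ put
\[
\nu=(1-\varepsilon)\nu_0+\varepsilon\rho,\qquad \mu=w^2\nu,\qquad \ell_\rho=L_n^{\mu,w}.
\]
The measure $\mu$ is $n$-admissible because $\nu_0$ is. By \eqref{eq:Lw} we have $\ell_\rho=w\,A_n^\mu(1/w)$, and so
\[
\varepsilon\int\ell_\rho^2\dd\rho\leq\int\ell_\rho^2\dd\nu=\int\big(A_n^\mu(1/w)\big)^2\dd\mu\leq\gamma_n^2\int w^{-2}\dd\mu=\gamma_n^2.
\]
Hence the function
\[
\varphi(\rho,\sigma)=\int\ell_\rho^2\dd\sigma-\frac{\gamma_n^2}{\varepsilon}
\]
satisfies $\varphi(\rho,\rho)\leq0$. It is affine in $\sigma$, and it is continuous in $\rho$ by Lemma \ref{lem:cont}. Lemma \ref{lem:Fan} gives $\rho\in X$ with $\varphi(\rho,\sigma)\leq0$ for every $\sigma\in X$. Taking for $\sigma$ the unit mass at $z\in\Omega$, we obtain $\ell_\rho(z)\leq\gamma_n/\sqrt\varepsilon$. This proves (i).

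By Theorem \ref{thm:mean} we can choose $\varepsilon<1$ with $\gamma_n/\sqrt\varepsilon<\Gamma_n$. The measure from (i) is a weak limit of finitely supported measures on $\Omega$. By Lemma \ref{lem:cont}, one of these is $n$-admissible and satisfies $\Lambda_n(\mu,w)<\Gamma_n$. Together with \eqref{eq:Lebw} this proves (ii).

For the last statement, take $w=1$, and let $\Omega$ be $[-1,1]$ if $d=1$ and the real unit ball if $d\geq2$. Lemma \ref{lem:lower} bounds the norm of every projection from below by a constant multiple of $\Gamma_n$ for large $n$. By (i), the same lower bound holds for $\gamma_n$.
\end{proof}

\begin{remark}
For $d=1$ and $n\leq10^6$, the factor in \eqref{eq:main} is less than $22$. By Lemma \ref{lem:lower}, the smallest norm of a projection on any compact set in the plane exceeds that on an interval by an asymptotic factor of at most $7\pi^2/20<3.5$. Part (i) with $w=1$ shows that any given probability measure can be corrected by replacing a fraction $\varepsilon$ of its mass, after which its Lebesgue constant is at most $\Gamma_n/\sqrt\varepsilon$.
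\end{remark}

\begin{remark}
If $\Omega$ is compact but not $n$-determining, there is still a projection of $C(\Omega)$ onto $\Pn_n|_\Omega$ of norm less than $\Gamma_n$. Fix $\Gamma'\in(\gamma_n,\Gamma_n)$. Applied to the closed $t$-neighborhood of $\Omega$, the proof above gives a projection $f\mapsto\sum_if(y_i)h_i$ with $h_i\in\Pn_n$ and $\sum_i|h_i|\leq\Gamma'$ on $\Omega$. Choose $x_i\in\Omega$ with $|x_i-y_i|\leq t$, and put $R_tf=\sum_if(x_i)h_i|_\Omega$. Then $\|R_t\|\leq\Gamma'$, and the restriction $R_t'$ of $R_t$ to the finite-dimensional space $\Pn_n|_\Omega$ tends to the identity as $t\to0$. For small $t$, the operator $(R_t')^{-1}R_t$ is the required projection.
\end{remark}

\begin{remark}\label{rem:dyadic}
One measure can serve all dyadic degrees at a small cost. Suppose that $\Omega$ is $n$-determining for every $n$, let $\nu_0$ have support $\Omega$, and let $c_k>0$ with $\sum_{k\geq1}c_k=1$. Repeat the proof of (i) with $w=1$ and $\varepsilon=1/2$, replacing $\ell_\rho^2$ by $\sum_{k\leq m}c_k\big(L^\mu_{2^k}/\Gamma_{2^k}\big)^2$. The set of all $\rho$ for which this sum is at most $2$ on $\Omega$ is then nonempty and closed, and it decreases with $m$. A point common to these sets gives $\Lambda_{2^k}(\mu)\leq(2/c_k)^{1/2}\,\Gamma_{2^k}$ for all $k\geq1$.
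\end{remark}

\subsection{Number of samples and computation of the weights}\label{sec:compute}
We now take $w=1$. The number of nodes can be controlled by passing to Fekete points of higher degree, as in Bloom \emph{et al.} (2012).

\begin{corollary}\label{cor:samples}
Let $\Omega\subset\C$ be compact with more than $n$ points. There is a measure $\mu$ supported on at most $n\lceil\log(n+1)\rceil+1$ points of $\Omega$ such that $\Lambda_n(\mu)\leq4\Gamma_n$.
\end{corollary}
\begin{proof}
Put $k=\lceil\log(n+1)\rceil$. If $\Omega$ has at most $kn+1$ points, Theorem \ref{thm:main} already gives the result. Otherwise, let $Y\subset\Omega$ be a set of $kn+1$ points that maximizes the modulus of the Vandermonde determinant. The Lagrange basis polynomials of $Y$ are bounded by $1$ on $\Omega$. For $p\in\Pn_n$, interpolation of $p^k$ therefore gives
\[
\|p\|_\Omega\leq(kn+1)^{1/k}\|p\|_Y\leq\mathrm e\,k^{1/k}\|p\|_Y\leq4\|p\|_Y.
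\]
Let $\mu$ be the measure that Theorem \ref{thm:main} provides for $Y$. Then $\|S_n^\mu(f)\|_\Omega\leq4\Gamma_n\|f\|_Y$ for all $f$.
\end{proof}

Lemma \ref{lem:Fan} is not constructive. On a finite set it can be replaced by the method of multiplicative weights, which Goranci \emph{et al.} (2024) used in the same way for graphs. The result is an average of orthogonal projections.

\begin{theorem}\label{thm:alg}
Let $\Omega\subset\C^d$ be an $n$-determining set of $m$ points. Put $W=\sqrt{2m}$ and $T=\lceil W\log m\rceil$. Starting from $v_1\equiv1$, define for $s=1,\ldots,T$ and $z\in\Omega$
\[
\mu_s(\{z\})=\frac1{2m}+\frac{v_s(z)}{2\sum_{\zeta\in\Omega}v_s(\zeta)},\qquad
v_{s+1}(z)=v_s(z)\Big(1+\frac{L_n^{\mu_s}(z)}{W}\Big).
\]
Then $T^{-1}\sum_{s=1}^TS_n^{\mu_s}$ is a projection of $C(\Omega)$ onto $\Pn_n$ of norm at most $4\Gamma_n$.
\end{theorem}
\begin{proof}
An average of projections onto $\Pn_n$ is again such a projection. Write $L_s=L_n^{\mu_s}$. The number $K_n^{\mu_s}(z,z)\mu_s(\{z\})$ is a diagonal entry of an orthogonal projection matrix, so it is at most $1$. By the Cauchy--Schwarz inequality,
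\[
L_s(z)\leq K_n^{\mu_s}(z,z)^{1/2}\leq W.
\]
Let $\rho_s$ be the probability measure proportional to $v_s$. Since $\rho_s\leq2\mu_s$, Corollary \ref{cor:mean} gives $\int L_s\dd\rho_s\leq\sqrt2\,\Gamma_n$. Each step thus multiplies $\sum_\zeta v_s(\zeta)$ by at most $\exp(\sqrt2\,\Gamma_n/W)$. As $1+t\geq2^t$ on $[0,1]$, we have for every $z\in\Omega$
\[
\frac{\log2}{W}\sum_{s=1}^TL_s(z)\leq\log v_{T+1}(z)\leq\log m+\frac{\sqrt2\,\Gamma_nT}{W}.
\]
Hence $T^{-1}\sum_sL_s(z)\leq(1+\sqrt2\,\Gamma_n)/\log2\leq4\Gamma_n$, which bounds the norm of the average.
\end{proof}

\section{Rational approximation and error localization}\label{sec:local}
In this section $d=1$. The constant in Theorem \ref{thm:main} does not depend on $w$, so the weight may vary with $n$ in any manner. We give two applications.

\subsection{Rational functions with prescribed poles}
\begin{corollary}
Let $\Omega\subset\C$ be compact with more than $n$ points, and let $q$ be a polynomial without zeros on $\Omega$. There is a finitely supported measure $\nu$ on $\Omega$ such that the orthogonal projection in $L^2(\nu)$ onto $\{p/q:p\in\Pn_n\}$ has norm at most $1+\frac75\log(n+1)$ on $C(\Omega)$.
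\end{corollary}
\begin{proof}
Take $\mu$ from Theorem \ref{thm:main}(ii) with $w=1/|q|$, and put $\nu=|q|^2\mu$. Since $\int|f-p/q|^2\dd\nu=\int|qf-p|^2\dd\mu$, the projection in question is $f\mapsto S_n^\mu(qf)/q$. Moreover, $\|S_n^\mu(qf)/q\|_\Omega=\|wS_n^\mu(qf)\|_\Omega\leq\Gamma_n\|f\|_\Omega$.
\end{proof}

The poles may cluster arbitrarily close to $\Omega$. With $q(z)=z^k$ and $n=2k$, the corollary covers trigonometric polynomials of degree $k$ on any compact subset of the circle with more than $2k$ points.

\subsection{Piecewise analytic functions}
Fix points $-1<\xi_1<\cdots<\xi_r<1$ and put $\delta(x)=\min_j|x-\xi_j|$. For an integer $m\geq1$, let $\mathcal F_m$ consist of the functions $f\in C^{m-1}[-1,1]$ whose restriction to each of the closed subintervals cut out by the $\xi_j$ extends analytically to a neighborhood of that subinterval. Saff \& Totik (1989) proved that for $f\in\mathcal F_m$ and $0<\eta'<1$ there are constants $C,c>0$ and polynomials $\psi_n\in\Pn_n$ with
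\begin{equation}\label{eq:ST}
|f(x)-\psi_n(x)|\leq Cn^{-m}\exp\big(-c\,(n\delta(x))^{\eta'}\big),\qquad x\in[-1,1].
\end{equation}

\begin{corollary}\label{cor:local}
Let $0<\eta<1$. There are finitely supported measures $\mu_n$ on $[-1,1]$, depending only on $n$, $\eta$ and the points $\xi_j$, with the following property. For every $m\geq1$ and $f\in\mathcal F_m$ there is a constant $C_f$, independent of $n$ and $x$, such that
\[
|f(x)-S_n^{\mu_n}(f,x)|\leq C_f\,\frac{\log(n+1)}{n^{m}}\exp\big(-(n\delta(x))^{\eta}\big),\qquad x\in[-1,1].
\]
\end{corollary}
\begin{proof}
Take $\mu_n$ from Theorem \ref{thm:main}(ii) with $w_n(x)=\exp\big((n\delta(x))^\eta\big)$, and choose $\eta'\in(\eta,1)$. The function $t^\eta-ct^{\eta'}$ is bounded above on $[0,\infty)$, so \eqref{eq:ST}, applied with this $\eta'$, gives $\|w_n(f-\psi_n)\|_{[-1,1]}=O(n^{-m})$. The result follows from \eqref{eq:main}.
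\end{proof}

\begin{remark}
At interior points away from an interior singularity, Gegenbauer projections gain one power of $n$ over the best uniform rate (Wang, 2020). The projections of Corollary \ref{cor:local} gain every power of $n$ there. The price is a factor $\log n$ near the singular points, whose positions must be known.
\end{remark}

\section{Concluding remarks}\label{sec:conclusion}
We have determined the worst-case order of the loss incurred by replacing best approximation with a well-chosen orthogonal projection. It is $\log n$ in one variable and $n^{(d-1)/2}$ in $d\geq2$ variables, so the interval and the ball are extremal among all compact sets up to constant factors. For a measure that is given rather than chosen, the same orders bound the Lebesgue function in mean square. The proof uses no recurrence relation and no asymptotics of orthogonal polynomials. It rests on the inclusion $\Pn_n\cdot\Pn_k\subset\Pn_{n+k}$ and on the dimensions of these spaces.

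Two questions remain. The measure in Theorem \ref{thm:main} depends on $n$, and Remark \ref{rem:dyadic} covers only dyadic degrees. We do not know whether every infinite compact set in the plane carries a single measure with $\Lambda_n(\mu)=O(\log n)$ for all $n$. We also do not know the best asymptotic constant in front of $\log n$. By Lemma \ref{lem:lower} and the proof of Theorem \ref{thm:mean}, it lies between $4/\pi^2$ and $\sqrt8/\log8$.

\section*{References}
{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Aptekarev, A., Denisov, S. \& Tulyakov, D. (2016) On a problem by Steklov. \emph{J. Amer. Math. Soc.}, 29, 1117--1165.
\item Bessonov, R. \& Nicolau, A. (2026) From local to global asymptotic behaviour of orthogonal polynomials. arXiv:2606.04640.
\item Bloom, T., Bos, L., Calvi, J.-P. \& Levenberg, N. (2012) Polynomial interpolation and approximation in $\C^d$. \emph{Ann. Polon. Math.}, 106, 53--81.
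\item Bourguignon, J.-P., Li, P. \& Yau, S.-T. (1994) Upper bound for the first eigenvalue of algebraic submanifolds. \emph{Comment. Math. Helv.}, 69, 199--207.
\item Fan, K. (1972) A minimax inequality and applications. \emph{Inequalities III}. Academic Press, 103--113.
\item Forster, J. (2002) A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.}, 65, 612--625.
\item Freud, G. (1971) \emph{Orthogonal Polynomials}. Pergamon Press.
\item Goranci, G., Henzinger, M., R\"acke, H., Sachdeva, S. \& Sricharan, A. R. (2024) Electrical flows for polylogarithmic competitive oblivious routing. \emph{Proc. 15th Innovations in Theoretical Computer Science Conference}.
\item Kadec, M. I. \& Snobar, M. G. (1971) Some functionals over a compact Minkowski space. \emph{Math. Notes}, 10, 694--696.
\item Kiefer, J. \& Wolfowitz, J. (1960) The equivalence of two extremum problems. \emph{Canad. J. Math.}, 12, 363--366.
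\item K\"ovari, T. \& Pommerenke, Ch. (1967) On Faber polynomials and Faber expansions. \emph{Math. Z.}, 99, 193--206.
\item Lorch, L. (1959) The Lebesgue constants for Jacobi series, I. \emph{Proc. Amer. Math. Soc.}, 10, 756--761.
\item Petras, K. (1990) On the minimal norms of polynomial projections. \emph{J. Approx. Theory}, 62, 206--212.
\item Saff, E. B. \& Totik, V. (1989) Polynomial approximation of piecewise analytic functions. \emph{J. London Math. Soc.} (2), 39, 487--498.
\item Schild, A., Rao, S. \& Srivastava, N. (2018) Localization of electrical flows. \emph{Proc. 29th ACM--SIAM Symposium on Discrete Algorithms}, 1577--1584.
\item S\"undermann, B. (1984) On projection constants of polynomial spaces on the unit ball in several variables. \emph{Math. Z.}, 188, 111--117.
\item Tyler, D. E. (1987) A distribution-free $M$-estimator of multivariate scatter. \emph{Ann. Statist.}, 15, 234--251.
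\item Wang, H. (2020) Optimal rates of convergence and error localization of Gegenbauer projections. arXiv:2008.00584.
\item Wang, H. (2023) Analysis of error localization of Chebyshev spectral approximations. \emph{SIAM J. Numer. Anal.}, 61, 952--972.
\item Xiang, S., Kong, D., Liu, G. \& Wang, L.-L. (2023) Pointwise error estimates and local superconvergence of Jacobi expansions. \emph{Math. Comp.}, 92, 1747--1778.
\item Yudin, V. A. (1975) Behavior of Lebesgue constants. \emph{Math. Notes}, 17, 233--235.
\end{list}}

\end{document}
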